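\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}\newcommand{\cT}{\mathcal T}
\newcommand{\ee}{\mathrm e}\newcommand{\eps}{\varepsilon}\newcommand{\f}{\varphi}
\DeclareMathOperator{\sn}{sn}\DeclareMathOperator{\cn}{cn}\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dc}{dc}\DeclareMathOperator{\am}{am}\DeclareMathOperator{\ord}{ord}
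\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Caustics of rotation numbers $1/q$]{Nearly elliptic domains with $1/q$-caustics close to the boundary are ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Birkhoff conjecture predicts that ellipses are the only integrable convex billiard tables. We prove a local version which requires only a discrete sequence of invariant curves. For every $q_0$ and every ellipse, discs included, a $C^8$-small perturbation with integrable rational caustics of rotation numbers $1/q$, $q\ge q_0$, is an ellipse. No eccentricity is excluded, no other caustic is assumed, and the neighborhood does not shrink as the eccentricity tends to zero. At the disc the linearized problem is degenerate. There the main idea is to let the Galois group of the roots of unity act on an analytic family of counterexamples, and so to produce caustics which were not assumed.
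\end{abstract}

\maketitle

\section{Introduction}

A billiard ball travels along straight lines inside a planar domain and leaves the boundary at the angle at which it arrived. The rule is local, but qualitative properties of the motion can determine the shape of the table. This article concerns one instance of this rigidity.

We first fix notation. A \emph{domain} is a bounded convex set $\Omega\subset\R^2$ whose boundary is $C^8$ and positively curved. We describe it by its support function $h=h_\Omega$ on $\T=\R/2\pi\Z$, so that $\rho=h+h''$ is the radius of curvature. An oriented line has coordinates $(\f,s)$, the direction of its normal and its signed distance from the origin. Suppose that a reflection occurs, at an angle $\delta\in(0,\pi)$, at the point with outer normal direction $\psi$. The incoming and outgoing lines are then
\begin{equation}\label{lines}
\f_\mp=\psi\mp\delta,\qquad s_\mp=h(\psi)\cos\delta\mp h'(\psi)\sin\delta .
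\end{equation}
The billiard map $T:(\f_-,s_-)\mapsto(\f_+,s_+)$ is an area-preserving twist map of a cylinder. Its generating function, taken from \cite{BM17,BM22}, is
\[
S_h(\f_-,\f_+)=2h(\psi)\sin\delta,\qquad \partial_{12}S_h=\tfrac12\rho(\psi)\sin\delta>0 .
\]

\subsection{Integrable billiards and the Birkhoff conjecture}
A \emph{caustic} is a convex curve whose tangent lines are reflected to tangent lines. These lines form an \emph{invariant circle} of $T$, by which we always mean a non-contractible one. In an ellipse every smaller confocal ellipse is a caustic. The Birkhoff conjecture asserts that no other table has such a family of caustics.

\begin{definition}
A rational number $p/q\in(0,1)$ is \emph{integrable} for $\Omega$ if $T$ has an invariant circle of rotation number $p/q$ consisting of periodic points. The domain is \emph{$q_0$-rationally integrable} if every rational in $(0,1/q_0)$ is integrable.
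\end{definition}

An integrable rational caustic in the sense of \cite{ADK,HKS} gives such a circle. We shall not need the caustic to be convex.

Bialy \cite{Bialy} showed that only the disc has its whole phase cylinder foliated by invariant circles. Bialy and Mironov \cite{BM22} proved a version of the conjecture for centrally symmetric tables. Avila, De Simoi and Kaloshin \cite{ADK} proved that a perturbation of an ellipse of small eccentricity is an ellipse if $1/q$ is integrable for \emph{all} $q\ge3$. Kaloshin and Sorrentino \cite{KS} extended this to every eccentricity. The caustics with small $q$ are far from the boundary, and Huang, Kaloshin and Sorrentino proposed to do without them.

\begin{conjecture}[\cite{HKS}]\label{conj}
Let $q_0\ge3$, and let $\cE$ be an ellipse of sufficiently small eccentricity $e>0$. Every $q_0$-rationally integrable domain which is smooth enough and close enough to $\cE$ is an ellipse.
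\end{conjecture}

They proved this for $q_0\le5$, and conditionally for larger $q_0$. Their proof uses $C^{40q_0}$ boundaries, rotation numbers $p/q$ with $p\le3$, and a $C^{3q_0}$-neighborhood which shrinks as $e\to0$. The conjecture has since been settled and extended in three ways.
\begin{itemize}
\item[-] Koval \cite{Koval} treated every $q_0$ and every $e\in(0,1)$ outside a locally finite set. He uses the rotation numbers $1/q$ and finitely many $p/q$ with $1<p\le7$.
\item[-] Huang \cite{Huang} treated every $e\in(0,1)$. He assumes all rationals in an interval, or a suitable sequence of them converging to an interior point together with finitely many others. An earlier result of his, described there, includes the disc but needs an interval of rotation numbers.
\item[-] Two preprints of OpenAI \cite{OAI} prove that a smooth table is an ellipse if a whole neighborhood of the boundary is continuously foliated by invariant circles. No closeness to an ellipse is assumed. Rational integrability yields such a foliation; compare \cite{KKZ}.
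\end{itemize}
Each of these needs caustics other than those of rotation numbers $1/q$, $q\ge q_0$. Our main result is that this sequence alone suffices, near every ellipse.

\begin{theorem}\label{main}
Let $q_0\ge3$, and let $\cE$ be an ellipse of eccentricity $e\in[0,1)$. There exists $\eps>0$ with the following property. If $\|h_\Omega-h_\cE\|_{C^8}<\eps$ and $1/q$ is integrable for $\Omega$ for every $q\ge q_0$, then $\Omega$ is an ellipse.
\end{theorem}

\begin{remark}
(\emph{i}) The disc is included. By compactness, for each $e_1<1$ a single $\eps(q_0,e_1)$ serves for all ellipses with semi-major axis $1$ and $e\le e_1$. In particular Conjecture \ref{conj} holds on a full neighborhood of the disc, with smoothness independent of $q_0$.

(\emph{ii}) The hypothesis provides a sequence of curves and no foliation, so \cite{OAI} does not apply. We do not use those preprints.

(\emph{iii}) By interpolation, $C^8$-closeness can be replaced by $C^0$-closeness together with a fixed $C^9$ bound.

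(\emph{iv}) We do not prove the global statement, in which closeness to an ellipse is dropped and only the rotation numbers $1/q$, $q\ge q_0$, are kept. Our $\eps$ is not effective.
\end{remark}

\section{The strategy of the proof}

\subsection{The scheme for $e>0$}
As in \cite{ADK,HKS,KS}, integrability of $1/q$ imposes a linear condition on the perturbation, up to a quadratic error (Section \ref{necessary}). We must show that these conditions force the perturbation to be tangent to the family of ellipses (Section \ref{noncirc}). We sum them into a Volterra equation, which continues the perturbation to the complex ellipse minus four points. We then show that these points are at most simple poles.

Complex singularities were used for such questions in \cite{PR,KS}. The three devices of this part are calibration, a Volterra equation and a local involution at the singular points. All three appear in Huang's treatment \cite{Huang} of interior rotation numbers. Here they are applied to a sequence tending to $0$.

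\subsection{The scheme for $e=0$}
At the disc the linear conditions leave all Fourier modes of order less than $q_0$ free, so a nonlinear argument is needed.

\smallskip\noindent\textbf{Step 1} (Section \ref{reduction}). The solutions near the disc form a finite-dimensional analytic set. An infinitesimal analogue is due to Huang and Kaloshin \cite{HK}. If the theorem fails, there is thus an analytic arc of counterexamples issuing from the disc.

\smallskip\noindent\textbf{Step 2} (Section \ref{propagation}). The equations for the rotation number $p/q$ are defined over $\Q(\ee^{2\pi ip/q})$. Galois conjugation shows that many new rotation numbers are integrable along the arc. These accumulate on a separatrix and force an analytic first integral near it. A second conjugation then gives all rationals except finitely many. The use of conjugate roots of unity is inspired by Koval \cite{Koval}, who proved in this way that certain matrices have full rank.

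\smallskip\noindent\textbf{Step 3} (Section \ref{onesided}). The leading part of the arc is a formal complex billiard with only positive Fourier modes. We show that it preserves an algebraic foliation, and deduce that it is a conic.

\smallskip\noindent\textbf{Step 4} (Section \ref{final}). Linearizing at this conic shows that the arc consists of ellipses.

\section{Necessary conditions for an integrable rotation number}\label{necessary}

\subsection{Maximizing configurations}
We use the following facts about twist maps; see \cite{MF}. An invariant circle is a Lipschitz graph, both over $\f$ and over the boundary. Invariant circles with rotation numbers in a compact subset of $(0,1)$ are uniformly Lipschitz. The maximizing periodic configurations of a given rotation number are orbits and lie on a Lipschitz graph.

A \emph{$(p,q)$-configuration} is a sequence with $0\le\f_{j+1}-\f_j\le2\pi$ and $\f_{j+q}=\f_j+2\pi p$. Its action $\cA_h=\sum_{j=0}^{q-1}S_h(\f_j,\f_{j+1})$ is linear in $h$. Let $M(\f_0)$ be the maximum of the action for given $\f_0$.

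Suppose that $s=U'(\f)$ is an invariant circle, and let $g$ be the induced bi-Lipschitz map of the variable $\f$. Then
\begin{equation}\label{calib}
\begin{gathered}
S_h(\f,\f')=U(\f')-U(\f)+\mathrm{const}-\mathcal D(\f,\f'),\\
\mathcal D(\f,\f')=\int_{g(\f)}^{\f'}\int_{\f}^{g^{-1}(t)}\partial_{12}S_h(r,t)\,dr\,dt\ \ge\ c\,|\f'-g(\f)|^2 ,
\end{gathered}
\end{equation}
with $c>0$. Indeed, the two sides of the first line have the same derivative in $\f'$, and $S_h(\f,g(\f))-U(g(\f))+U(\f)$ has zero derivative.

\begin{lemma}\label{max}
Periodic orbits on an invariant circle maximize the action. The number $p/q$ is integrable if and only if $M$ is constant. In that case the maximizer with given $\f_0$ is unique and nondegenerate.
\end{lemma}

\begin{proof}
If $M$ is constant, every $\f_0$ belongs to a maximizing periodic orbit, and these orbits fill an invariant circle. The other assertions follow by summing \eqref{calib} along a configuration.
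\end{proof}

The next lemma is known \cite{FS}; we include its short proof.

\begin{lemma}\label{family}
Let $h_\tau(\psi)$, $0\le\tau\le\tau_0$, be a jointly real-analytic family of support functions of domains. If $p/q$ is integrable for infinitely many $\tau$, then it is integrable for all $\tau$.
\end{lemma}

\begin{proof}
The set of such $\tau$ is closed by Lemma \ref{max}. Near each of its points the maximizer with given $\f_0$ stays unique and nondegenerate, so $M$ is analytic in $(\tau,\f_0)$. The accumulation points of the set therefore form an open and closed subset of $[0,\tau_0]$.
\end{proof}

\subsection{Elliptic billiards}
Let $\cE=\{(-a\sin\phi,b\cos\phi)\}$ with $a>b$, and let $h$ be its support function. We use the standard notation for elliptic integrals and Jacobi functions; in particular $\sd=\sn/\mathrm{dn}$ and $\dc=\mathrm{dn}/\cn$. For $0<\lambda<b$, the confocal caustic with semi-axes $\sqrt{a^2-\lambda^2}$ and $\sqrt{b^2-\lambda^2}$ gives the invariant circle $s=\sqrt{h(\f)^2-\lambda^2}$. On it, $T$ preserves $d\f/s$, and $\sin\delta=\lambda h(\psi)/ab$. By \cite{CF}, in the form of \cite[Lemma 2.1]{DCR}, the map is the translation by $\Delta$ in the variable $u=F(\phi;k)$. Here, with $\omega$ the rotation number,
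\begin{equation}\label{ell}
k^2=\frac{a^2-b^2}{a^2-\lambda^2},\qquad \Delta=2F\Big(\arcsin\frac\lambda b;k\Big),\qquad \omega=\frac{\Delta}{4K(k)} .
\end{equation}
Put $\theta=\pi u/2K(k)$. For a function $\mu$ on $\partial\cE$, written in the variable $\theta$ belonging to $\omega=1/q$, set
\[
\cM_q\mu(\theta)=\frac1q\sum_{j=0}^{q-1}\mu\Big(\theta+\frac{2\pi j}q\Big).
\]

\begin{lemma}\label{quad}
Let $h_\Omega=h+f$ and $\mu=fh$. If $1/q$ is integrable for $\Omega$, where $q\ge3$, then the oscillation of $\cM_q\mu$ is at most $Cq^2\|f\|_{C^1}^2$. The constant is locally uniform in $\cE$.
\end{lemma}

\begin{proof}
Apply \eqref{calib} to the circle of $\cE$ with $\omega=1/q$. The map $g$ is conjugate to a rotation by a uniformly bi-Lipschitz map, and $c/q\le g(\f)-\f<\pi$. In the integral keep only the quarter of the $t$-interval next to $g(\f)$. There $c/q\le t-r\le3\pi/2$, so $\mathcal D\ge cq^{-1}|\f'-g(\f)|^2$.

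Let $\f^*$ be an orbit on this circle and $\f$ a configuration with $\f_0=\f_0^*$. Put $d=\max|\f_j-\f_j^*|$. Since $d\le C\sum|\f_{j+1}-g(\f_j)|$, we get
\[
\cA_h(\f)\le\cA_h(\f^*)-cq^{-2}d^2 .
\]
By \eqref{lines} and $\sum\delta_j=\pi$, we have $\sum_j|\partial_j\cA_f|\le C\|f\|_{C^1}$ at every configuration. Hence the function $M$ of $\Omega$ satisfies
\[
0\le M(\f_0)-\cA_h(\f^*)-\cA_f(\f^*)\le\max_d\,\big(C\|f\|_{C^1}d-cq^{-2}d^2\big)\le Cq^2\|f\|_{C^1}^2 .
\]
Both $M$ and $\cA_h(\f^*)$ are constant. Finally $\cA_f(\f^*)=(2q\lambda/ab)\,\cM_q\mu$, and $q\lambda$ is bounded below.
\end{proof}

\section{The case $e>0$: the linearized problem}\label{noncirc}

\begin{proposition}\label{linear}
Let $e>0$ and $\mu\in L^2(\T)$. If $\cM_q\mu$ is constant for all $q\ge q_0$, then $(1-e^2\sin^2\phi)\,\mu$ is a trigonometric polynomial in $\phi$ of degree at most $2$.
\end{proposition}

\subsection{A Volterra equation}
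Let $x=\pi F(\phi;e)/2K(e)$. By \eqref{ell}, $k^2$ is an even analytic function of $\omega$ near $0$, equal to $e^2$ at $0$. The angle variable $\theta=\Theta(x,\omega)$ satisfies $\Theta(0,\omega)=0$ and
\begin{equation}\label{Theta}
\partial_x\Theta=\frac{K(e)}{K(k)}\Big(1-(k^2-e^2)\sd^2\big(2K(e)x/\pi;e\big)\Big)^{-1/2}.
\end{equation}
Let $\Sigma$ be the set of poles of the function $\sd$ in this formula. Put
\[
\alpha(x,\omega)=\ee^{-i(\Theta-x)/\omega}\,\partial_x\Theta=1+\sum_{j\ge1}\alpha_j(x)\,\omega^j .
\]
The $\alpha_j$ are holomorphic on the universal cover of $\C\setminus\Sigma$, with $|\alpha_j|\le C^j$ locally uniformly. The $n$-th Fourier coefficient of $\cM_{|n|}\mu$ is
\begin{equation}\label{Ln}
L_n(\mu)=\frac1{2\pi}\int_0^{2\pi}\mu(x)\,\ee^{-inx}\alpha(x,1/n)\,dx=\hat\mu_n+O\big(\|\mu\|_{L^2}/|n|\big).
\end{equation}

\begin{lemma}\label{volt}
If $L_n(\mu)=0$ for $|n|\ge q_0$, then $\mu$ is real-analytic and continues along every path in $\C\setminus\Sigma$. As $x\to x_*\in\Sigma$ in a sector of finite opening, each branch grows at most like a power of $|x-x_*|^{-1}$.
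\end{lemma}

\begin{proof}
Take $N\ge q_0$ with $|\alpha_j|\le(N/2)^j$ on $\R$. For $0<t<2\pi$ let $\beta_j(t)=\frac1{2\pi}\sum_{|n|\ge N}n^{-j}\ee^{int}$. This is a Bernoulli polynomial minus a trigonometric polynomial, so it extends to an entire function. The extension satisfies
\[
\beta_j(t)-\beta_j(t+2\pi)=\frac{i^jt^{j-1}}{(j-1)!},\qquad |\beta_j(t)|\le CN^{1-j}\ee^{N|t-\pi|},
\]
where the bound comes from the Taylor series at $\pi$. For $0<x<2\pi$, the identity $\sum_{|n|\ge N}L_n(\mu)\ee^{inx}=0$ becomes
\begin{equation}\label{volterra}
\mu(x)+\int_0^x\mathcal K(y,x-y)\mu(y)\,dy=E(x),\qquad
\mathcal K(y,t)=\sum_{j\ge1}\alpha_j(y)\frac{i^jt^{j-1}}{(j-1)!},
\end{equation}
with the entire right-hand side
\[
E(x)=\sum_{|n|<N}\hat\mu_n\ee^{inx}-\int_0^{2\pi}\mu(y)\sum_{j\ge1}\alpha_j(y)\beta_j(x-y+2\pi)\,dy .
\]
The kernel is entire in $t$ and holomorphic in $y$ on the universal cover of $\C\setminus\Sigma$. Picard iteration gives a holomorphic solution on this cover, and by uniqueness it equals $\mu$ on $(0,2\pi)$. The base point $0$ can be moved, so $\mu$ is analytic on all of $\T$.

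Let $y$ approach $x_*$ along a ray, and put $d=|y-x_*|$. For $|\omega|\le cd$, formula \eqref{Theta} gives $\partial_x\Theta=1+O(\omega^2/d^2)$ and $\Theta-y=O(\omega^2/d)$. So $\alpha$ is bounded there, and $|\alpha_j(y)|\le C(cd)^{-j}$. It follows that $|\mathcal K(y,x-y)|\le C/d$ for $x$ between $y$ and $x_*$. Gronwall's inequality in \eqref{volterra} gives the growth bound, uniformly over the rays of a sector.
\end{proof}

\subsection{The singular points}
\begin{proof}[Proof of Proposition \ref{linear}]
The map $x\mapsto\ee^{i\phi}=(\cn+i\sn)(2K(e)x/\pi;e)$ is an unramified covering from $\C\setminus\Sigma$ onto the Riemann sphere minus the four points where $\sin\phi=\pm1/e$. By Lemma \ref{volt}, $\mu$ continues along every path in this punctured sphere. It has a single-valued branch on the slit half-cylinder
\[
\mathcal H=\{\im\phi\ge0\}\setminus\{\sin\phi\in\R,\ |\sin\phi|\ge1/e\},
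\]
which retracts to the real circle. We study this branch at the puncture where $\sin\phi=1/e$, using the local coordinate $y=\sin\phi-1/e$. The other three punctures are treated in the same way.

Let $q\ge q_0$ be odd, and let $k,\Delta,K,K'$ belong to $\omega=1/q$. Since $k>e$, the function $\am(\cdot\,;k)$ maps the strip $0\le\im u<K'$ into $\mathcal H$. Thus $\sum_{j=0}^{q-1}\mu(\am(u+j\Delta;k))$ is constant on this strip. We have $\sn(K+iK'+v;k)=\dc(v;k)/k$, and \eqref{ell} gives $\dc(\Delta/2;k)=k/e$. So the points of the line $\im u=K'$ lying over punctures are $\pm K+iK'\pm\Delta/2$ modulo $4K$.

As $q$ is odd, $2K\notin\Delta\Z$. Hence exactly two terms of the sum can be singular at $u=K+iK'+\Delta/2$. Writing $y(t)=\dc(\Delta/2+t;k)/k-1/e$, we find that $\mu(y(t))+\mu(y(-t))$, defined for small $t$ with $\im t<0$, extends holomorphically to $t=0$. In other words,
\begin{equation}\label{invol}
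\mu+\mu\circ\iota_q=g_q ,
\end{equation}
where $g_q$ is holomorphic at $y=0$ and $\iota_q$ is the involution $y(t)\mapsto y(-t)$. Its expansion is $\iota_q(y)=-y+c_qy^2+\cdots$, with $c_q=y''(0)/y'(0)^2$. As $q\to\infty$ we have $y'(0)\to0$ and $y''(0)\to(1-e^2)/e$. We may therefore choose odd $q,q'$ with $c_q\ne c_{q'}$. Put
\[
G=\iota_q\circ\iota_{q'},\qquad G(y)=y+(c_q-c_{q'})y^2+\cdots .
\]

Relation \eqref{invol} continues to the universal cover of a punctured disc. There $\iota_q$ is lifted so as to lower $\arg y$ by about $\pi$, and its square is the deck transformation. Applying \eqref{invol} twice shows that the change of $\mu$ around the puncture is $\mathcal J=g_q\circ\iota_q-g_q$. This function is holomorphic at $0$ and does not depend on $q$. It is odd under both involutions, hence invariant under $G$, hence constant, hence zero.

So $\mu$ is single-valued near the puncture, and by Lemma \ref{volt} it has at most a pole there. By \eqref{invol}, $\mu\circ G-\mu$ is holomorphic at $0$. A pole of $\mu$ of order $n\ge2$ would give it a pole of order $n-1$, so the pole is at most simple.

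Loops around the four punctures generate the fundamental group. Thus $\mu$ is a rational function of $\ee^{i\phi}$ with at most simple poles at these points, which is the assertion.
\end{proof}

\section{The case $e=0$: reduction to an analytic family}\label{reduction}

Increasing $q_0$ weakens the hypothesis of Theorem \ref{main}, so we assume that $q_0$ exceeds a large absolute constant. Let $\mathcal S$ be the class of domains for which $1/q$ is integrable for all $q\ge q_0$.

\begin{proposition}\label{arc}
Suppose that non-elliptic domains of $\mathcal S$ converge to the unit disc in $C^8$. Then there is a jointly real-analytic family $h_\tau(\psi)$, $0\le\tau\le\tau_0$, of support functions of domains in $\mathcal S$, with $h_0=1$, which contains no ellipse for $\tau>0$.
\end{proposition}

\subsection{The equations in the Lazutkin parametrization}
Rescale $\Omega$ so that $\int_\T\rho^{1/3}d\psi=2\pi$. Following \cite{Laz}, put
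\[
x=\int_0^\psi\rho^{1/3}d\psi,\qquad \kappa=\frac{d\psi}{dx}=\rho^{-1/3}=1+\chi(x).
\]
The function $\chi$ has mean zero, and it is $C^6$-small when $\Omega$ is $C^8$-close to the unit disc. Conversely, a small $\chi$ of mean zero defines a domain provided that
\begin{equation}\label{closing}
\int_\T\kappa^{-2}\ee^{i\psi}dx=0 .
\end{equation}
The signed angle between the tangent at $x$ and the chord to $x+y$ is
\begin{equation}\label{angle}
\delta(x,y)=\arctan\frac{\int_0^1\kappa(x+ty)^{-2}\sin\big(y\int_0^t\kappa(x+t'y)dt'\big)dt}{\int_0^1\kappa(x+ty)^{-2}\cos\big(y\int_0^t\kappa(x+t'y)dt'\big)dt}.
\end{equation}
Apply Taylor's formula with integral remainder to $\delta/y$. The linear term vanishes (Appendix \ref{app}), so
\begin{equation}\label{taylor}
2\delta(x,y)/\kappa(x)=y+y^3c(x)+y^4R(x,y).
\end{equation}
Both $c$ and $R$ vanish for $\chi=0$. They are built from $y$ and the values $\chi^{(j)}(x+ty)$, with $j\le3$ and $0\le t\le1$. The operations used are sums, products, integrals over $t$, and power series converging near $\chi=0$, $y=0$. In particular the formulas make sense for complex $\chi$, and in Banach algebras.

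Fix $q\ge q_0$ and put $\gamma=2\pi/q$. Let $\Pi$ be the projection on the Fourier modes divisible by $q$, and let $\Delta_\gamma v=v(\cdot+\gamma)-2v+v(\cdot-\gamma)$. We seek orbits $x_j=X(\theta+j\gamma)$, where $X(\theta)=\theta+\gamma^2v(\theta)$ and $\Pi v=0$. The two steps at $X(\theta)$ are $y_\pm=\gamma\pm\gamma^2(v(\theta\pm\gamma)-v(\theta))$. By \eqref{taylor}, the reflection law $\delta(X,y_+)+\delta(X,-y_-)=0$ reads $\gamma^{-2}\Delta_\gamma v+\cN_q(\chi,v)=0$, where
\[
\cN_q(\chi,v)=c(X)\,\frac{y_+^2+y_+y_-+y_-^2}{\gamma^2}\,\Delta_\gamma v+\sum_\pm\frac{y_\pm^4}{\gamma^4}\,R(X,\pm y_\pm).
\]
Equivalently, with $\Gamma_q=\gamma^2\Delta_\gamma^{-1}(1-\Pi)$,
\begin{equation}\label{LS}
v=-\Gamma_q\cN_q(\chi,v),\qquad \Pi\,\cN_q(\chi,v)=0 .
\end{equation}
The Fourier multiplier of $\Gamma_q$ is bounded uniformly in $q$. So is its norm on $C^0$, as one sees by summing twice along an orbit of the rotation.

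\begin{lemma}\label{real}
If $\chi$ is small in $C^3$ and $1/q$ is integrable, then \eqref{LS} has a continuous solution with $\|v\|_{C^0}\le C\|\chi\|_{C^3}$.
\end{lemma}

\begin{proof}
The $q$ steps $y_j$ of an orbit on the invariant circle add up to $2\pi$, so one of them is at most $\gamma$. The angle $\delta$ is monotone in $y$, so \eqref{taylor} gives $|y_{j+1}-y_j|\le C\|\chi\|_{C^3}\gamma^4$ as long as $y_j\le2\gamma$. By induction this holds along the whole orbit. Summing twice gives $|x_j-\theta-j\gamma|\le C\|\chi\|_{C^3}\gamma^2$, where $\theta$ is the mean of $x_j-j\gamma$. Finally, $\theta$ is a continuous and strictly increasing function of $x_0$, so it parametrizes the circle.
\end{proof}

For $0\le L\le\infty$ put
\[
\|\chi\|_L=\sup_n\,(1+|n|)^6\ee^{\min(|n|,L)}|\hat\chi_n|,\qquad
\|v\|_\cB=\sup_n\,(1+|n|)^3\ee^{\min(|n|,q,L)}|\hat v_n| .
\]
The second norm defines a translation-invariant Banach algebra $\cB$, with a multiplication constant independent of $q$ and $L$. Call $\chi$ \emph{admissible} if $L=\infty$, or if $\hat\chi_n=0$ for $|n|>q^2$.

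\begin{lemma}\label{complex}
There are $\eps_0,C>0$, independent of $q$ and $L$, with the following property. For admissible $\chi$ with $\|\chi\|_L<\eps_0$, the first equation in \eqref{LS} has a unique small solution $v_q(\chi)\in\cB$. It is holomorphic in $\chi$, and $\|v_q(\chi)\|_\cB\le C\|\chi\|_L$. For $n=\pm q$, let $\Phi_n(\chi)$ be the $n$-th Fourier coefficient of $\mathcal O_q(\chi)=\Pi\cN_q(\chi,v_q(\chi))$, multiplied by $\gamma^4(n^2-1)/(12in)$. Then
\begin{equation}\label{Phi}
|\Phi_n(\chi)-\hat\chi_n|\le Cq^{-6}\ee^{-\min(q,L)}\|\chi\|_L^2 .
\end{equation}
\end{lemma}

\begin{proof}
Admissibility gives $\|\chi^{(j+r)}\|_\cB\le C\,r!\,q^{2r}\|\chi\|_L$ for $j\le3$ and $r\ge0$. For $L=\infty$ this follows from $|n|^r\le r!\,q^r\ee^{|n|/q}$. The arguments of $\chi^{(j)}$ in $\cN_q$ have the form $\theta\pm t\gamma+\gamma^2V$, with $\|V\|_\cB\le3\|v\|_\cB$. For small $v$ the series
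\[
\chi^{(j)}(\theta\pm t\gamma+\gamma^2V)=\sum_{r\ge0}\frac{(\gamma^2V)^r}{r!}\,\chi^{(j+r)}(\theta\pm t\gamma)
\]
therefore converges in $\cB$, and its norm is at most $C\|\chi\|_L$. Integrals over $t$, taken on each Fourier coefficient, preserve such bounds.

So $\cN_q$ is holomorphic and bounded by $C\|\chi\|_L$ on a product of balls of fixed radii. Cauchy's estimates and the contraction principle give $v_q$. They also show that $\mathcal O_q$ differs from its linear part by at most $C\|\chi\|_L^2$ in $\cB$. By Appendix \ref{app}, the linear part of $\Phi_n$ is $\hat\chi_n$. The normalizing factor is $O(q^{-3})$, and \eqref{Phi} follows.
\end{proof}

\subsection{Proof of Proposition \ref{arc}}
We first show that a domain of $\mathcal S$ with $\|\chi\|_0$ small is analytic. Let $L<\infty$ satisfy $\|\chi\|_L<\eps_0$, and let $\chi_q$ be the truncation of $\chi$ to $|n|\le q^2$.

For real arguments and in the sup norm, $\cN_q$ is $C\|\chi\|_{C^4}$-Lipschitz in $v$ and $C$-Lipschitz in $\chi\in C^3$. The solution from Lemma \ref{real} therefore differs from $v_q(\chi_q)$ by at most $C\|\chi-\chi_q\|_{C^3}$, and the same bound holds for $\mathcal O_q(\chi_q)$. Hence, for $|n|=q$,
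\[
|\Phi_n(\chi_q)|\le Cq^{-3}\|\chi-\chi_q\|_{C^3}\le Cq^{-7}\ee^{-\min(q,L)}\|\chi\|_L .
\]
Together with \eqref{Phi}, and treating the modes $|n|<q_0$ separately, this gives
\[
\|\chi\|_L\le\max\big\{\ee^{q_0}\|\chi\|_0,\ C\|\chi\|_L^2+Cq_0^{-1}\|\chi\|_L\big\}.
\]
If $q_0$ is large and $\eps_0$ is small, the second entry is at most $\frac12\|\chi\|_L$. Since $\|\chi\|_L$ is finite and continuous in $L$, we obtain $\|\chi\|_L\le\ee^{q_0}\|\chi\|_0$ for all $L$, and so for $L=\infty$.

Now work in the space with $L=\infty$. By \eqref{Phi}, the map which keeps the modes $|n|<q_0$ and replaces the others by $\Phi_n(\chi)$ is holomorphic and tangent to the identity. The equations $\Phi_n=0$, $|n|\ge q_0$, thus define a finite-dimensional analytic manifold near $0$.

On its real points, $\mathcal S$ is defined by \eqref{closing} and the equations $\mathcal O_q=0$, $q\ge q_0$. These are necessary by Lemma \ref{real} and uniqueness. They are sufficient because $X$ is then a diffeomorphism. All of them are holomorphic on one fixed neighborhood of $0$, so they define an analytic set.

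Ellipses are characterized by $\kappa^2\in\operatorname{span}(1,\cos2\psi,\sin2\psi)$, that is, by $(\kappa''/\kappa)'+4\kappa\kappa'=0$. They therefore form an analytic subset. The curve selection lemma \cite{Loj} says that a point in the closure of a semianalytic set is the endpoint of an analytic arc lying otherwise in that set. Applied to the non-elliptic solutions, it gives the required family. \qed

\section{Propagation of integrability}\label{propagation}

Let $h_\tau$ be the family of Proposition \ref{arc}. After translations and homotheties we may write
\[
h_\tau=1+\sum_{|n|\ge2}a_n(\tau)\ee^{in\psi}.
\]
Let $\Lambda$ be the set of roots of unity $\ee^{2\pi ip/q}\ne1$ such that $p/q$ is integrable for every $\tau$. It contains $\zeta_q=\ee^{2\pi i/q}$ for $q\ge q_0$.

\begin{proposition}\label{cofinite}
The set $\Lambda$ contains all but finitely many roots of unity.
\end{proposition}

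\subsection{The reduced action}
Let $\gamma=2\pi p/q$ in lowest terms, and $\zeta=\ee^{i\gamma}$. Write a $(p,q)$-configuration as $\f_j=\theta+(j-\frac12)\gamma+u_j$ with $\sum u_j=0$, and put $d_j=(u_{j+1}-u_j)/2$. The action divided by $2q\sin(\gamma/2)$ is
\begin{equation}\label{action}
\frac1q\sum_{j=0}^{q-1}h\Big(\theta+j\gamma+\frac{u_j+u_{j+1}}2\Big)\Big(\cos d_j+\cot\frac\gamma2\,\sin d_j\Big).
\end{equation}
For $h=1$ it has a nondegenerate maximum at $u=0$. For $h$ near $1$, the nearby critical value in $u$ is the \emph{reduced action}
\[
\sum_{n\in q\Z}F_{\zeta,n}(a)\,\ee^{in\theta}.
\]
By Lemmas \ref{max} and \ref{family}, $\zeta\in\Lambda$ if and only if $F_{\zeta,n}(a(\tau))\equiv0$ for all $n\neq0$. Indeed, for small $\tau$ all maximizers are close to those of the disc. Conversely, if the reduced action is constant, the critical points in $u$ are orbits and fill an invariant circle.

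For $n\ne0$, the formal series $F_{\zeta,n}$ equals $a_n$ plus monomials $a_{j_1}\cdots a_{j_r}$ with $r\ge2$ and $j_1+\dots+j_r=n$. Substitute $u=-iv$ and $\cot(\gamma/2)=i(\zeta+1)/(\zeta-1)$ in \eqref{action}. All coefficients then become rational functions of $\zeta$ over $\Q$. So for every field automorphism $\sigma$ of $\C$, acting on coefficients,
\begin{equation}\label{galois}
\sigma F_{\zeta,n}=F_{\sigma\zeta,n}.
\end{equation}

Let $\nu=\min_{2\le n<q_0}(\ord_\tau a_n)/n$. We claim that the coefficient of $\tau^j$ in $h_\tau$ is a trigonometric polynomial of degree at most $j/\nu$. Assume this below the order $j$. At order $j$, the nonlinear terms of the reduced action then have degree at most $j/\nu$. For $|n|\ge q_0$ and $|n|>j/\nu$, the equation $F_{\zeta_{|n|},n}=0$ shows that $a_n$ has no term $\tau^j$. For $|n|<q_0$ the claim holds by the definition of $\nu$.

In particular $0<\nu<\infty$. Replacing $\tau$ by a power of $\tau$, we assume that $\nu$ is an integer, and we write
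\[
a_n=\tau^{\nu|n|}b_n,\qquad b_n\in\C[[\tau]].
\]
Let $m$ be the least index $n\ge2$ with $b_n(0)\ne0$. Then $m<q_0$.

Regarding the $b_j$ as variables, put $G_{\zeta,n}(b)=\tau^{-\nu|n|}F_{\zeta,n}(a)$. Modulo any power of $\tau$ this is a polynomial, and
\begin{equation}\label{G}
G_{\zeta,n}(b)\equiv b_n+P_{\zeta,n}(b)\pmod\tau .
\end{equation}
Here each monomial of $P_{\zeta,n}$ has at least two factors, whose indices have the sign of $n$ and add up to $n$.

Suppose that $n>m$, $q\mid n+m$ and $q\nmid m$. By Appendix \ref{app}, the coefficient of $b_{\pm m}b_{\pm n}$ in $P_{\zeta,\pm(n+m)}$ is
\begin{equation}\label{B}
B_\zeta=\Big(\cot\frac\gamma2-m\cot\frac{m\gamma}2\Big)\Big(\cot\frac\gamma2+n\cot\frac{m\gamma}2\Big).
\end{equation}
As a function of $\gamma$ near $0$, this has the form $B_1(\gamma)+(n+m)B_2(\gamma)$. The functions $B_1,B_2$ are even, analytic and independent of $n$, and
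\[
B_2(\gamma)=\frac{m^2-1}{3m}\Big(1-\frac{4m^2-1}{60}\gamma^2+O(\gamma^4)\Big).
\]
So for large $n$ it is strictly decreasing on a fixed interval $(0,\gamma_0)$. Hence there is $N_0>q_0$ such that $B_{\zeta_q}\ne B_{\zeta_{q'}}$ whenever $n\ge N_0$ and $q,q'\ge N_0$ are distinct divisors of $n+m$.

\subsection{Galois conjugation}
The group $\hat\Z^\times=\prod_\ell\Z_\ell^\times$ acts on the roots of unity by $\zeta\mapsto\zeta^t$. Each $t$ is induced by an automorphism of $\C$.

\begin{lemma}\label{conjug}
There is $N\ge N_0$ with the following property. Let $t\in\hat\Z^\times$ fix all roots of unity of order at most $N$. Suppose that for each $n>N$ the set $\Lambda\cap\Lambda^t$ contains either
\begin{itemize}
\item[(a)] a root $\zeta$ with $\zeta^n=1$, or
\item[(b)] $\zeta_q$ and $\zeta_{q'}$, for two distinct divisors $q,q'\ge N_0$ of $n+m$.
\end{itemize}
Then $\Lambda^t=\Lambda$.
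\end{lemma}

\begin{proof}
Treat the low modes $y=(b_j)_{2\le|j|<q_0}$ as indeterminates. By \eqref{G}, the equations $G_{\zeta_{|n|},n}=0$, $|n|\ge q_0$, have a unique solution $\beta(y)$ with these low modes. Its entries lie in the Noetherian ring $\C[y][[\tau]]$. Choose $N$ so that the ideal generated by all $G_{\zeta,n}(\beta(y))$, with $\zeta\in\Lambda$ and $n\neq0$, is already generated by those with $|n|\le N$.

Let $\sigma$ induce $t$, and let $b'=\sigma b$, with $\sigma$ acting on Taylor coefficients. By \eqref{galois}, $b'$ satisfies all the equations of $\Lambda^t$. Moreover $b'_j(0)=0$ for $2\le|j|<m$, and $b'_{\pm m}(0)\ne0$. Let $\beta$ be $\beta(y)$ evaluated at the low modes of $b'$. With the $\tau$-adic absolute value, put
\[
\epsilon=\max_{\zeta\in\Lambda,\ 0<|n|\le N}|G_{\zeta,n}(\beta)|,\qquad \eta=\sup_n|b'_n-\beta_n| .
\]
By the choice of $N$, we have $|G_{\zeta,n}(\beta)|\le\epsilon$ for all $\zeta\in\Lambda$ and all $n\ne0$.

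We claim that $\eta\le\epsilon$. Suppose not, and take $n$ with $|b'_n-\beta_n|=\eta$ and $|n|$ minimal. Then $|n|\ge q_0$; by symmetry assume $n>0$. For $\zeta\in\Lambda\cap\Lambda^t$, every difference $G_{\zeta,j}(b')-G_{\zeta,j}(\beta)$ is smaller than $\eta$.

If $n\le N$, then (a) holds with $\zeta=\zeta_n$. In case (a), formula \eqref{G} shows that the difference for $j=n$ is $b'_n-\beta_n$ plus terms smaller than $\eta$. This is a contradiction.

In case (b) take $j=n+m$. Apart from $b_mb_n$, every monomial of $P_{\zeta,n+m}$ containing an index $\ge n$ also contains an index $<m$. The latter factor is the same for $b'$ and $\beta$, and it is divisible by $\tau$. Therefore
\[
\big|(b'-\beta)_{n+m}+B_\zeta\,b_m'\,(b'-\beta)_n\big|<\eta\qquad\text{for }\zeta=\zeta_q,\ \zeta_{q'} .
\]
Subtracting gives $|b'_n-\beta_n|<\eta$, again a contradiction. This proves the claim.

For $q_0\le|n|\le N$, both $b'$ and $\beta$ satisfy $G_{\zeta_{|n|},n}=0$ exactly. Induction on $|n|$ in \eqref{G} gives $|b'_n-\beta_n|\le|\tau|\eta$ for $|n|\le N$. The equations defining $\epsilon$ involve only roots of order at most $N$, so $b'$ satisfies them. Using \eqref{G} once more, we get $\epsilon\le|\tau|\eta\le|\tau|\epsilon$.

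Hence $\epsilon=\eta=0$, and $b'$ satisfies all the equations of $\Lambda$. Applying $\sigma^{-1}$ gives $\Lambda\subset\Lambda^t$. There are finitely many roots of each order, so equality holds.
\end{proof}

\begin{lemma}\label{primes}
For infinitely many primes $\ell\equiv1\pmod m$, the set $\Lambda$ contains all primitive $\ell$-th roots of unity.
\end{lemma}

\begin{proof}
Let $\ell\equiv1\pmod{(q_0+m)!}$ be a large prime. Take any $t\in\Z_\ell^\times$; it fixes all roots of order prime to $\ell$. Write $n>N$ as $j\ell^r$ with $\ell\nmid j$. If $j\ge q_0$, then (a) holds with $\zeta_j$. Otherwise $r\ge1$, and $j+m$ divides $n+m$. Then (b) holds with $q=n+m$ and $q'=(n+m)/(j+m)$, which are large and prime to $\ell$. So $\Lambda^t=\Lambda$, and $\zeta_\ell^t\in\Lambda$.
\end{proof}

\subsection{An interval of integrable rotation numbers}
We need two classical results on area-preserving maps. First, a nondegenerate maximizing periodic orbit of our twist map is hyperbolic, with positive multipliers \cite{MM}. Second, near a hyperbolic fixed point an analytic area-preserving map has, in suitable analytic coordinates, the form $(\xi,\eta)\mapsto(\xi U(\xi\eta),\eta/U(\xi\eta))$ \cite{Moser}.

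\begin{lemma}\label{interval}
There is an open interval $J$ such that $\ee^{2\pi i\omega}\in\Lambda$ for all rational $\omega\in J$.
\end{lemma}

\begin{proof}
Consider the reduced action for $\zeta_m$. Subtract its mean and divide by $\tau^{\nu m}$. By \eqref{G}, the result tends in $C^2$ to $2\operatorname{Re}(b_m(0)\ee^{im\theta})$ as $\tau\to0$. So for small $\tau>0$, which we now fix, there is exactly one maximizing orbit $O$ of rotation number $1/m$, and it is nondegenerate. Put $f=T^m$. In Moser's coordinates near a point $o\in O$, the function $I=\xi\eta$ is $f$-invariant. Near $T^jo$ we define $I$ as $I\circ T^{-j}$.

Lemma \ref{primes} provides disjoint invariant circles $C_\ell$ of periodic points, with rotation numbers $\frac{(\ell-1)/m}{\ell}$. A subsequence converges to an invariant circle $C$ of rotation number $1/m$. By Lemma \ref{max}, $O$ is the only periodic orbit on $C$. Each of the $m$ arcs of $C\setminus O$ is therefore a branch of the unstable manifold of one endpoint and of the stable manifold of the other. The map $T$ permutes the arcs cyclically, so $f$ moves them all in the same direction. Iterating $f$ extends $I$ along an arc from its two endpoints. This gives analytic functions $I^u$ and $I^s$ near the arc.

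We show that $I^u=I^s$. A $T$-orbit on $C_\ell$ has $\ell$ points, and $f$ has rotation number $1-1/\ell$ on $C_\ell$. So $f$ takes each point of the orbit to a neighboring one in the cyclic order. The points of the orbit in a small box around $o$ are consecutive, and hence $I$ takes a single value on them. Now let $x\in C_\ell$ be close to a given point of the arc. By construction, both $I^u(x)$ and $I^s(x)$ are values of $I$ at points of the $T$-orbit of $x$ in this box, so they agree. Thus $I^u-I^s$ vanishes on infinitely many disjoint graphs converging to the arc, and so it vanishes identically.

We have obtained a $T$-invariant analytic function $I$ near $C$, with $I=0$ on $C$ and $dI\ne0$ on $C\setminus O$. Near $o$, the circle $C$ bounds one quadrant of Moser's chart. The circles $C_\ell$ pass through this quadrant, for otherwise their orbits would leave along the other unstable branch. So on the side of $C$ where the $C_\ell$ lie, the nearby level sets of $I$ are regular invariant circles converging to $C$.

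On each of these circles $T$ preserves the smooth measure induced by $I$ and the area, so it is conjugate to a rotation. The rotation number is continuous in the level and tends to $1/m$. It never equals $1/m$, since $O$ is the only maximizing orbit. Hence all rationals in some interval are integrable for this value of $\tau$.

Some interval with rational endpoints serves for uncountably many $\tau$. Lemma \ref{family} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{cofinite}}
The group $\mathcal G=\{t:\Lambda^t=\Lambda\}$ is closed in $\hat\Z^\times$. We show that it is open.

Let $\ell$ be any prime, and take $\ell^r>N$. Let $t\in\Z_\ell^\times$ satisfy $t\equiv1\pmod{\ell^r}$. Then (a) holds with $\zeta_{\ell^r}$ if $\ell^r\mid n$, and with $\zeta_n$ otherwise. So $t\in\mathcal G$.

Now let $\ell>N$ be large. Let $t\in\Z_\ell^\times$ be congruent modulo $\ell$ to a ratio $p'/p$, where $p/\ell$ and $p'/\ell$ lie in $J$. Then (a) holds with $\zeta_\ell^{p'}$ if $\ell\mid n$, and with $\zeta_n$ otherwise. So again $t\in\mathcal G$. By the P\'olya--Vinogradov inequality, the residues $p$ with $p/\ell\in J$ do not lie in one coset of a proper subgroup. Hence these $t$ generate $\Z_\ell^\times$.

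Thus $\mathcal G$ is open. The orbit of a root of unity of order $q$ under an open subgroup becomes equidistributed as $q\to\infty$, by Weyl's criterion and the bound for Gauss sums. For large $q$ every such orbit meets $\ee^{2\pi iJ}$, and therefore lies in $\Lambda$. \qed

\section{One-sided billiards}\label{onesided}

Reducing the equations $G_{\zeta,n}=0$, $n>0$, modulo $\tau$, we see that the series $1+\sum_{n\ge2}b_n(0)z^n$ satisfies the hypothesis of the next proposition.

\begin{proposition}\label{conic}
Let $h=1+\sum_{n\ge2}c_nz^n\in\C[[z]]$, and put $c_n=0$ for $n<0$. Suppose that, for all but finitely many roots of unity $\zeta$, we have $F_{\zeta,n}(c)=0$ for all positive multiples $n$ of the order of $\zeta$. Then $h^2=1+\epsilon z^2$ for some $\epsilon\in\C$.
\end{proposition}

We think of $z$, $\xi$, $w$ as $\ee^{i\psi}$, $\ee^{i\delta}$, $\ee^{i\f}$. Put $D=z\,d/dz$. The isotropic coordinates of the boundary point are
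\[
Z=z(h-Dh),\qquad W=(h+Dh)/z,\qquad\text{with}\quad dZ=-z^2dW .
\]
By \eqref{lines}, the outgoing line is $\pi(z,\xi)=(s,w)$, where
\begin{equation}\label{pencil}
w=z\xi,\qquad s=\tfrac12(Z/w+Ww).
\end{equation}
The incoming line is $\pi(z,1/\xi)$. A direct computation gives
\begin{equation}\label{jac}
\pi^*\Big(ds\wedge\frac{dw}w\Big)=\tfrac12(h-D^2h)(\xi^{-1}-\xi)\,\frac{dz}z\wedge\frac{d\xi}\xi .
\end{equation}

\subsection{An invariant algebraic foliation}
We look for a first integral $P=s+\sum_{n\ge1}Q_n(s)w^n$. This means that $P\circ\pi\in\C(\xi)[[z]]$ is invariant under $\xi\mapsto1/\xi$. At order $z^n$, the condition expresses
\[
(\xi^n-\xi^{-n})\,Q_n\big(\tfrac12(\xi+\xi^{-1})\big)
\]
through $Q_1,\dots,Q_{n-1}$, as a function which is odd under $\xi\mapsto1/\xi$. So $P$ exists and is unique. By induction, $Q_n$ is rational, with poles only at the points $\cos(\pi p/q)\in(-1,1)$.

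Also by induction, $Q_n=O(s^{1-n})$ at infinity. Indeed, as $\xi\to\infty$, every $z$-coefficient of $s\circ\pi$ and of $(Q_jw^j)\circ\pi$, $j<n$, is $O(\xi)$, and the same holds for the incoming line. Finally, uniqueness and $\pi(z,-\xi)=-\pi(z,\xi)$ give $P(-s,-w)=-P(s,w)$.

\begin{lemma}\label{algebraic}
We have $wP_w/P_s=A/B$ for coprime $A,B\in\C[s,w]$ and some $d\ge1$, with the following properties. The polynomial $B$ has degree $d-1$ and contains the monomial $s^{d-1}$ with coefficient $1$. The polynomial $A$ has degree at most $d$ and is divisible by $w$. Under $(s,w)\mapsto(-s,-w)$, they have the parities of $d-1$ and $d$ respectively.
\end{lemma}

\begin{proof}
Put $R=wP_w/P_s\in\C(s)[[w]]$. Consider a point $s_*=\cos(\pi p/q)$, and let $\zeta=\ee^{2\pi ip/q}$. At $(s_*,0)$ the billiard map $T$ is a formal diffeomorphism preserving $ds\wedge dw/w$. It fixes the line $w=0$ pointwise, with normal multiplier $\xi^2$, and $T^q$ is tangent to the identity.

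The formal vector field $\log T^q$ vanishes on $w=0$ and preserves the form. It therefore has a Hamiltonian $H\in\C[[s-s_*,w]]$, with $H(s_*,0)=0$ and $H\circ T=H$. Up to sign, $H_s(s,0)=\log\xi^{2q}$, which has a simple zero at $s_*$.

An invariant element of $\C((s-s_*))[[w]]$ is determined by its restriction to $w=0$. So $H$ is a function of $P$, and $R=wH_w/H_s$. By the Weierstrass preparation theorem, there is a series $s_*(w)=s_*+O(w)$ such that $(s-s_*(w))R$ is regular at $(s_*,0)$.

Suppose now that $\zeta$ is not one of the exceptional roots. The reduced action is constant, so the critical points of \eqref{action} are periodic orbits. They form a formal curve of fixed points of $T^q$, transverse to $w=0$, on which $dH=0$. Thus $H$ is a unit times the square of the equation of this curve, and $R$ itself is regular at $(s_*,0)$.

Multiply $R$ by the factors $s-s_*(w)$ of the finitely many exceptional roots. The $w$-coefficients of the product have no finite poles and have bounded degree. So $R$ is a rational function of $s$ over the field $\C((w))$.

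On the other hand, the estimate on $Q_n$ gives $R/s\in\C[[w/s,1/s]]$. In particular, the coefficients of the expansion of $R$ at $s=\infty$ lie in $\C[w]$. They satisfy a linear recurrence over $\C((w))$, and hence one over $\C(w)$. Therefore $R\in\C(s,w)$.

Being a power series in $w/s$ and $1/s$, the rational function $R/s$ is regular at the point $[s:w:1]=[1:0:0]$ of the projective plane. This gives the assertions on degrees. The others follow from $R(s,0)=0$ and $R(-s,-w)=-R(s,w)$.
\end{proof}

The rationality step is an elementary case of a theorem of Hironaka and Matsumura \cite{HM}: formal meromorphic functions along a projective line in the plane are rational.

\subsection{Proof of Proposition \ref{conic}}
Write
\[
\pi^*\Big(B\,ds+A\frac{dw}w\Big)=U\frac{d\xi}\xi+V\frac{dz}z,\qquad U=\tfrac12(Ww-Z/w)\,B+A .
\]
The zeros of $U$ are the lines through the boundary point at which the pencil \eqref{pencil} is tangent to the foliation. Regard $Z,W$ for a moment as independent variables, and substitute $s=\frac12(Z/w+Ww)$. By Lemma \ref{algebraic}, $w^dU$ becomes a polynomial in $t=w^2$:
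\[
\cT(Z,W,t)=\sum_{j=0}^d\cT_j(Z,W)\,t^j,\qquad \cT_0=-(Z/2)^d,\qquad \cT_d=(Y/2)^d .
\]
Here $Y^d$ is a monic polynomial of degree $d$ in $W$ alone, and we choose the Laurent series $Y=W+O(1)$ in $1/W$. Along a line with fixed $(s,w)$, the function $U$ is affine. Hence
\begin{equation}\label{pde}
(\partial_W-t\,\partial_Z)^2\cT=0 .
\end{equation}

Return to the boundary curve, and view $U,V$ as Laurent polynomials in $\xi$ over $\C((z))$. They have no common zero $\xi\neq0,\pm1$ in an algebraic closure of this field. Indeed, by \eqref{jac} such a zero would give $A=B=0$ at $\pi(z,\xi)$. Since $A$ and $B$ are coprime, this point would lie in $\C^2$. Then \eqref{pencil} would be a linear relation over $\C$ between $1$, $Z$ and $W$, which is impossible because $W$ has a pole.

The invariance of $P\circ\pi$ shows that $V/U$ is odd under $\xi\mapsto1/\xi$. So the zeros of $U$, with multiplicities, are symmetric under this inversion. Thus $\cT_jz^{2j}=\pm\cT_{d-j}z^{2(d-j)}$, with a sign independent of $j$. For $j=0$, comparison of leading terms fixes the sign and gives $Z=z^2Y$. We conclude that
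\begin{equation}\label{ode}
\frac{dZ}Z=-\frac{dW}Y,\qquad \cT_j=-\cT_{d-j}\,(Z/Y)^{d-2j}.
\end{equation}

Let $g$ be the least positive integer with $Y^g\in\C(W)$. Then $g$ divides $d$, and it is the degree of $Y$ over $\C(W)$. We claim that $g\le2$.

Suppose first that $Z$ and $W$ are algebraically dependent. By \eqref{ode}, $Y$ belongs to the function field $\C(Z,W)$. Given a $g$-th root of unity, the subfield $\C(W,Y)$ has a place over $W=\infty$ at which $W/Y$ takes this value. At a place of $\C(Z,W)$ above it, $W/Y=-d\log Z/d\log W$ takes the rational value $-\ord Z/\ord W$. Hence $g\le2$.

Suppose next that $Z$ and $W$ are independent, and that $g\ge3$. If $\cT_j\ne0$, then \eqref{ode} puts $Y^{d-2j}$ in $\C(Z,W)$. Being algebraic over $\C(W)$, it lies in $\C(W)$, so $g\mid2j$. Therefore $\cT$ is a polynomial in $t^{g'}$ for some $g'\ge2$. Sorting the powers of $t$ in \eqref{pde} modulo $g'$ gives $\cT_{ZW}=0$, and then $\cT_{ZZZ}=0$. Thus $d\le2$, which contradicts $g\mid d$.

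So $Y^2=(W-c)^2-4\epsilon$ for some constants $c,\epsilon$. We integrate \eqref{ode}, using $Z=z(1+O(z^2))$ and $zW=1+O(z^2)$. This gives $c=0$ and
\begin{equation}\label{hyperbola}
W=1/Z+\epsilon Z,\qquad Y=1/Z-\epsilon Z .
\end{equation}
Since $2h=Z/z+Wz$ and $z^2=Z/Y$, we obtain $4h^2=2Z(Y+W)+4\epsilon z^2=4+4\epsilon z^2$. \qed

\section{Proof of the main result}\label{final}

In both cases we argue by contradiction. Suppose that non-elliptic domains $\Omega_i$, for which all $1/q$ with $q\ge q_0$ are integrable, converge to $\cE$ in $C^8$.

\subsection{The case $e>0$}
The support functions of ellipses form a smooth five-dimensional submanifold of $L^2$. Let $\cE_i$ be the ellipse nearest to $\Omega_i$ in $L^2$, and put $f_i=h_{\Omega_i}-h_{\cE_i}\ne0$. Then $\cE_i\to\cE$ and $\|f_i\|_{C^8}\to0$, and $f_i$ is orthogonal to the tangent space at $\cE_i$.

Let $\mu_i$ be the function of Lemma \ref{quad}, written in the variable $x$ of $\cE_i$. Dropping the index, put $\eta=\|\mu\|_{H^6}$ and $t=\|\mu\|_{L^2}/\eta\le1$. By the Gagliardo--Nirenberg inequality,
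\begin{equation}\label{GN}
\|f\|_{C^1}^2\le C\|\mu\|_{L^2}^{3/2}\eta^{1/2}=C\eta\,t^{1/2}\|\mu\|_{L^2}.
\end{equation}
Fix $L\ge q_0$ and let $N=Lt^{-1/6}$. For $L<|n|\le N$ we use Lemma \ref{quad} and \eqref{Ln}, and for $|n|>N$ we use the $H^6$ bound. This gives
\begin{align*}
\Big(\sum_{|n|>L}|\hat\mu_n|^2\Big)^{1/2}
&\le C\big(N^{5/2}\eta\,t^{1/2}+L^{-1/2}\big)\|\mu\|_{L^2}+N^{-6}\eta\\
&\le C\big(L^{5/2}\eta+L^{-1/2}\big)\|\mu\|_{L^2}.
\end{align*}
Since $\eta\to0$, the sequence $\mu_i/\|\mu_i\|_{L^2}$ is precompact in $L^2$. Let $\mu\ne0$ be a limit point. By Lemma \ref{quad} and \eqref{GN}, $\cM_q\mu$ is constant for every $q\ge q_0$.

By Proposition \ref{linear}, the solutions of these equations form a space of dimension at most five. Applying Lemma \ref{quad} to nearby ellipses shows that this space contains $fh_\cE$ for every tangent vector $f$ at $\cE$. So $\mu/h_\cE$ is a tangent vector. It is also orthogonal to the tangent space, which is a contradiction.

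\subsection{The case $e=0$}
Take the family $h_\tau$ of Proposition \ref{arc}. By Propositions \ref{cofinite} and \ref{conic},
\[
h^+:=1+\sum_{n\ge2}b_n(0)z^n=\sqrt{1+\epsilon z^2},
\]
and $\epsilon\neq0$ because $b_m(0)\ne0$.

Let $\tilde h_\tau$ be the support function of the centered ellipse which has mean $1$ and the same coefficients $a_{\pm2}(\tau)$ as $h_\tau$. It is a constant multiple of $(1+\alpha\ee^{2i\psi}+\bar\alpha\ee^{-2i\psi})^{1/2}$, with $\alpha$ analytic in $\tau$. Its coefficients therefore have the form $\tau^{\nu|n|}\tilde b_n$, with $\tilde b_n(0)=b_n(0)$. They satisfy the equations $G_{\zeta,n}=0$ for all $\zeta\ne\pm1$.

As $h_\tau$ is not an ellipse for $\tau>0$, we have $b-\tilde b=\tau^r(f+O(\tau))$ for some $r\ge1$ and $f\ne0$. Here $f_{-n}=\bar f_n$ and $f_2=0$. So $f^+=\sum_{n\ge3}f_nz^n$ is nonzero. For $\zeta\in\Lambda\setminus\{-1\}$, it solves the equations $F_{\zeta,n}=0$ linearized at $h^+$. The action is linear in $h$, and we are differentiating a critical value. These equations therefore say that
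\begin{equation}\label{lastlin}
\sum_{j=0}^{q-1}f^+(z_j)\sin\delta_j=0
\end{equation}
along the family of periodic orbits of $h^+$ belonging to $\zeta=\ee^{i\gamma}$.

These orbits are explicit. From \eqref{pencil} one finds $s^2-\epsilon w^2=1-\sin^2\delta/(h^+)^2$, so this quantity is a first integral. The chord of \eqref{hyperbola} through $Z_0$ and $Z_1$ satisfies $Z_0^{-1}+Z_1^{-1}=2s/w$ and $(Z_0Z_1)^{-1}=\epsilon+w^{-2}$. Substitution shows that the chords joining consecutive points
\[
Z_j=\frac{\zeta^jX}{1+\varkappa\,\zeta^{2j}X^2},\qquad \varkappa=\frac{\epsilon}{4\cos^2(\gamma/2)},
\]
lie on the level $\cos^2(\gamma/2)$. So these points form the periodic orbits, with parameter $X$, and $\sin\delta_j=h^+(z_j)\sin(\gamma/2)$.

Write $f^+h^+=\sum_{j\ge n_0}\mu_jZ^j$, where $n_0\ge3$ and $\mu_{n_0}\ne0$. If $\zeta^n=1$, the coefficient of $X^n$ in \eqref{lastlin} gives
\[
\sum_{l\ge0}\mu_{n-2l}\binom{n-l-1}{l}(-\varkappa)^l=0 .
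\]
(Expansions with these binomial coefficients also occur in \cite{Koval}.) For $n\equiv n_0\pmod2$ and $n\ge n_0$, the left-hand side is a polynomial in $\varkappa$ of exact degree $(n-n_0)/2$.

Take $n=\ell$ or $n=2\ell$ according to the parity of $n_0$, where $\ell$ is a large prime. The roots $\ee^{2\pi ij/n}$ with $0<j<n/2$ have order at least $\ell$, so they all lie in $\Lambda$. They give $\lceil n/2\rceil-1$ distinct zeros of the polynomial. Since $n_0\ge3$, this exceeds its degree. This contradiction completes the proof of Theorem \ref{main}. \qed

\appendix
\section{Three expansions}\label{app}

\subsection*{The chord angle}
Up to $O(y^3)$, the angle \eqref{angle} is the mean of the phase $\kappa ty+\frac12\kappa't^2y^2$ with respect to the weight $1-2ty\kappa'/\kappa$ on $0\le t\le1$. This mean is $\frac12\kappa y+(\frac16-\frac23+\frac12)\kappa'y^2+O(y^3)$. The coefficient of $y^2$ vanishes, as claimed in \eqref{taylor}.

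\subsection*{The linear part of $\Phi_n$}
We have $2i\delta=\log I_+-\log I_-$, where
\[
I_\pm=\int_0^y\kappa(x+t)^{-2}\exp\Big(\pm i\int_x^{x+t}\kappa\Big)dt .
\]
Take the variation $\chi=\ee^{inx}$ at $\kappa=1$, and suppose that $\ee^{iny}=1$. The first variation of $\log I_\pm$ is
\[
\Big(\frac{-2\pm1/n}{1\pm n}\mp\frac1n\Big)\chi .
\]
Hence the first variation of $2\delta/\kappa$ is $\big(\frac{6in}{n^2-1}-y\big)\chi$. Adding the values for $y=\pm\gamma$ gives $\frac{12in}{n^2-1}\chi$, which is the linear part of $\gamma^4\cN_q(\chi,0)$. Since $\cN_q(0,v)=0$, the term $v_q(\chi)$ does not contribute at first order.

\subsection*{The coefficient \eqref{B}}
Let $h=1+f$, $\theta_j=\theta+j\gamma$ and $\bar u_j=(u_j+u_{j+1})/2$. The quadratic part of \eqref{action} is the mean over $j$ of
\[
f'(\theta_j)\,\bar u_j+\cot\frac\gamma2\,f(\theta_j)\,d_j-\frac12d_j^2 .
\]
A mode $d_j=X_r\ee^{ir\theta_j}$ corresponds to $\bar u_j=-i\cot(r\gamma/2)\,d_j$. For $f=a_m\ee^{im\psi}+a_n\ee^{in\psi}$, the terms of frequency $n+m$ are therefore
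\[
X_na_m\Big(\cot\frac\gamma2+m\cot\frac{n\gamma}2\Big)+X_ma_n\Big(\cot\frac\gamma2+n\cot\frac{m\gamma}2\Big)-X_mX_n .
\]
The critical value is $a_ma_n$ times the product of the two brackets. Since $\cot(n\gamma/2)=-\cot(m\gamma/2)$, this is \eqref{B}. The result is unchanged when $(m,n)$ is replaced by $(-m,-n)$.

\begin{thebibliography}{99}
\bibitem{ADK} A. Avila, J. De Simoi, V. Kaloshin, \emph{An integrable deformation of an ellipse of small eccentricity is an ellipse}, Ann. of Math. 184 (2016), 527--558.
\bibitem{Bialy} M. Bialy, \emph{Convex billiards and a theorem by E. Hopf}, Math. Z. 214 (1993), 147--154.
\bibitem{BM17} M. Bialy, A. E. Mironov, \emph{Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. 313 (2017), 102--126.
\bibitem{BM22} M. Bialy, A. E. Mironov, \emph{The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables}, Ann. of Math. 196 (2022), 389--413.
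\bibitem{CF} S.-J. Chang, R. Friedberg, \emph{Elliptical billiards and Poncelet's theorem}, J. Math. Phys. 29 (1988), 1537--1550.
\bibitem{DCR} J. Damasceno, M. J. Dias Carneiro, R. Ram\'irez-Ros, \emph{The billiard inside an ellipse deformed by the curvature flow}, Proc. Amer. Math. Soc. 145 (2017), 705--719.
\bibitem{FS} C. Fierobe, A. Sorrentino, \emph{On the existence of periodic invariant curves for analytic families of twist maps and billiards}, arXiv:2407.17090.
\bibitem{HM} H. Hironaka, H. Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan 20 (1968), 52--82.
\bibitem{Huang} G. Huang, \emph{Interior caustics and rigidity near noncircular ellipses}, arXiv:2610.24848.
\bibitem{HK} G. Huang, V. Kaloshin, \emph{On the finite dimensionality of integrable deformations of strictly convex integrable billiard tables}, arXiv:1809.09341.
\bibitem{HKS} G. Huang, V. Kaloshin, A. Sorrentino, \emph{Nearly circular domains which are integrable close to the boundary are ellipses}, Geom. Funct. Anal. 28 (2018), 334--392.
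\bibitem{KKZ} V. Kaloshin, C. E. Koudjinan, K. Zhang, \emph{Birkhoff conjecture for nearly centrally symmetric domains}, Geom. Funct. Anal. 34 (2024), 1973--2007.
\bibitem{KS} V. Kaloshin, A. Sorrentino, \emph{On the local Birkhoff conjecture for convex billiards}, Ann. of Math. 188 (2018), 315--380.
\bibitem{Koval} I. Koval, \emph{Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse}, Invent. Math. (2026); arXiv:2111.12171.
\bibitem{Laz} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973), 185--214.
\bibitem{Loj} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES, 1965.
\bibitem{MM} R. S. MacKay, J. D. Meiss, \emph{Linear stability of periodic orbits in Lagrangian systems}, Phys. Lett. A 98 (1983), 92--94.
\bibitem{MF} J. N. Mather, G. Forni, \emph{Action minimizing orbits in Hamiltonian systems}, Lecture Notes in Math. 1589, Springer, 1994, 92--186.
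\bibitem{Moser} J. Moser, \emph{The analytic invariants of an area-preserving mapping near a hyperbolic fixed point}, Comm. Pure Appl. Math. 9 (1956), 673--692.
\bibitem{OAI} OpenAI, \emph{Continuous phase foliations create analytic caustic collars} and \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprints, 24 September 2026, github.com/openai/math.
\bibitem{PR} S. Pinto-de-Carvalho, R. Ram\'irez-Ros, \emph{Non-persistence of resonant caustics in perturbed elliptic billiards}, Ergodic Theory Dynam. Systems 33 (2013), 1876--1890.
\end{thebibliography}

\end{document}
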